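\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cI}{\mathcal I}
\newcommand{\bPhi}{\boldsymbol\Phi}

\title{\large\bf AHN'S LINE ENSEMBLE AND PRODUCTS OF SHORT-RANGE RANDOM MATRICES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove universality of the largest singular values for long products of
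short-range random matrices. The factors have independent centred real or
complex entries and a fixed finite-range variance profile on a torus of
dimension $d\geq3$, and their number is proportional to the volume. Under an
explicit condition, the logarithms of the squared singular values converge to
Ahn's line ensemble, or its real analogue, up to a linear time change and a
common independent Brownian shift. We show that the condition is also
necessary. In three dimensions it holds for nearest-neighbour matrices with
complex Gaussian entries or random signs, and fails for real Gaussian entries.
For entries with a bounded density we prove that the top Lyapunov exponents are
asymptotically equally spaced, and compute them. The results also cover band
matrices and full i.i.d.\ matrices. The proof combines reciprocal evaluations
of Laguerre--P\'olya functions with renewal theory for two random walks.
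\end{abstract}

\section{Introduction}

\subsection{Setting and motivation}

Let $Y_n=X_n\cdots X_1$ be a product of independent $N\times N$ random
matrices. For complex Ginibre factors and $n\asymp N$, the largest singular
values have a limit which interpolates between Airy statistics and Gaussian
fluctuations about equally spaced points \cite{ABK,LWW}. Ahn \cite{Ahn}
realised this limit as a line ensemble, obtained from Brownian motion on
$\mathscr{GL}_N(\C)$, and proved that it attracts a class of right-unitarily
invariant products. Assiotis and Mirsajjadi \cite{AM} derived a stochastic
equation for the corresponding entire function. Assiotis and Li \cite{AL}
showed that this equation characterises the ensemble, with universality as one
of their motivations.

How large is the universality class? Ahn conjectured that it contains complex
matrices with i.i.d.\ entries, predicted a real analogue, and predicted that the
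top Lyapunov exponents become equally spaced under general assumptions
\cite[Sections~1.3--1.4]{Ahn}. For i.i.d.\ entries, the norm of the image of one
vector \cite{HaninNica} and the global distribution of singular values
\cite{HaninJiang} are known to be universal. For real Ginibre factors, Liu and
Zou \cite{LiuZou} recently settled the regime $n=o(N)$. Equal spacing of
Lyapunov exponents is known in solvable models \cite{Newman,AVP}, and Drogin
\cite{Drogin} obtained lower bounds of order $1/N$ on the gaps for certain
models with dense blocks.

All these models are of mean-field type. In physics the same statistics are
expected much more widely, for non-unitary dynamics with local interactions in a
weak-disorder phase \cite{DLNZ}. Here we study the simplest local model, in
which $X_k$ couples only nearby sites of a lattice. Each row then has a bounded
number of nonzero entries, there is no rotational symmetry, and the volume is the
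only large parameter. We determine exactly when Ahn's ensemble appears at depth
proportional to the volume. To our knowledge, Ginibre-product edge statistics
had not previously been established for factors of bounded range.

\subsection{Main results}

Let $\F=\R$ and $\beta=1$, or $\F=\C$ and $\beta=2$, and put $\alpha=2/\beta$.
Fix an $\F$-valued random variable $\omega$ with
\[
 \E\omega=0,\qquad \E|\omega|^2=1,\qquad
 \E|\omega|^{4r_0}<\infty\quad\text{for some }r_0>1,
\]
and with $\E\omega^2=0$ if $\F=\C$. Its fourth cumulant is
$\kappa=\E|\omega|^4-1-\alpha\geq-\alpha$.

A \emph{profile} is an $N\times N$ stochastic matrix $P$ invariant under a
transitive group of permutations of the sites. It is doubly stochastic. With
independent copies $\omega_k(x,y)$ of $\omega$, set
\[
 X_k(x,y)=\sqrt{P(x,y)}\,\omega_k(x,y),\qquad Y_n=X_n\cdots X_1,
\]
and let $\sigma_1(Y_n)\geq\sigma_2(Y_n)\geq\cdots$ be the singular values.
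Write $\Pi$ for the matrix with all entries $1/N$, and put
\[
 g_k=\sum_xP^k(x,y)^2,\qquad \mathfrak t_N=\left(1-\|P-\Pi\|^2\right)^{-1}.
\]
By transitivity, $g_k$ does not depend on $y$.

\begin{defn}
A sequence of profiles with $N\to\infty$ is \emph{transient} if
\[
 \mathfrak t_N=o(N),\qquad g_1\to s,\qquad
 \sum_{k\geq1}\left(g_k-N^{-1}\right)\to G<\infty .
\]
We then put $q=G/(1+G)$.

A \emph{lattice profile} is given by a fixed, finitely supported probability
$p$ on $\Z^d$ such that differences of points in its support generate a
subgroup of finite index $h$. We take $P(x,y)=p(x-y)$ on $(\Z/L\Z)^d$, with
$N=L^d$ and $L\to\infty$ coprime to $h$. In this case $s=\sum_xp(x)^2$, and $q$
is the probability that two independent $p$-walks from the origin of $\Z^d$
meet at some positive time.
\end{defn}

Lattice profiles in $d\geq3$ are transient, and the two definitions of $(q,s)$
agree (Lemma~\ref{lem:walks}). For $d\leq2$ we have $q=1$. The decisive
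parameter is
\begin{equation}\label{eq:rho}
 \rho=(1+\alpha)q+\kappa s .
\end{equation}
When $\rho<1$ we define
\begin{equation}\label{eq:ab}
 a=\frac{(1-q)^2}{1-\rho},\qquad b=\frac{(1-q)(\rho-q)}{1-\rho},\qquad
 \mathsf M_t=\ee^{\sqrt b\,\mathsf B_t-bt/2},
\end{equation}
where $\mathsf B$ is a standard Brownian motion, independent of everything
else. We will see that $s\leq q$, so $b\geq0$.

As in \cite{AL}, the state space is the positive Laguerre--P\'olya class
\[
 \mathscr E_+=\Big\{\ee^{-\mathsf dz}\prod_{i\geq1}(1-x_iz):\
 \mathsf d\geq0,\ x_1\geq x_2\geq\cdots\geq0,\
 \gamma:=\mathsf d+\sum_ix_i<\infty\Big\},
\]
with locally uniform convergence.

\begin{defn}\label{def:limit}
Let $\mathbf B$ be an $N\times N$ matrix of independent Brownian motions in
$\F$ with $\E|\mathbf B_{xy}(t)|^2=t$, and let
\[
 \dd\mathbf Y=2^{-1/2}\,\dd\mathbf B\,\mathbf Y-\tfrac N4\mathbf Y\,\dd t,
 \qquad \mathbf Y_0=I .
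\]
We denote by $\bPhi^\beta$ the limit in law in $C(\R_+;\mathscr E_+)$ of
$\det(I-z\mathbf Y_t^*\mathbf Y_t/N)$, by $x_i(t)$ its reciprocal zeros, and put
$\xi_i^\beta(t)=\log x_i(t)$.
\end{defn}

For $\beta=2$, the process $\bPhi^\beta$ is the evolution of \cite{AM,AL}
started from $\ee^{-z}$, and $(\xi_i^\beta)$ is Ahn's line ensemble
\cite[Corollary~1.4]{AL}. Proposition~\ref{prop:transfer} proves, for both
values of $\beta$, that the limit exists and that $\xi_i^\beta(t)$ is almost
surely finite for each $t>0$.

Let $\mathbf H_t=Y_{tN}^*Y_{tN}/N$ when $tN$ is an integer, with linear
interpolation in between. Our main theorem is the following.

\begin{thm}\label{thm:main}
Suppose that the profiles are transient and $\rho<1$. Then
\[
 \det(I-z\mathbf H_t)\longrightarrow\bPhi^\beta_{at}(\mathsf M_tz)
 \qquad\text{in law in }C(\R_+;\mathscr E_+).
\]
In particular, in finite-dimensional distributions in $i\geq1$ and $t>0$,
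\[
 2\log\sigma_i(Y_{\lfloor tN\rfloor})-\log N\longrightarrow
 \xi_i^\beta(at)+\sqrt b\,\mathsf B_t-\frac{bt}2 .
\]
For fixed $i$ and $t>0$, the $i$th left and right unit singular vectors
$\mathbf w$ of $Y_{\lfloor tN\rfloor}$ are delocalised: $N\sum_x|\mathbf w(x)|^4$
is tight.
\end{thm}

Thus the gaps between the curves depend on the model only through $\beta$ and
the speed $a$. The next result takes the limits in the other order. It concerns
the Lyapunov exponents $\lambda_j=\lim_{n\to\infty}n^{-1}\log\sigma_j(Y_n)$,
which exist almost surely in $[-\infty,\infty)$ by the subadditive ergodic
theorem.

\begin{thm}\label{thm:lyapunov}
Suppose that $\omega$ has a bounded density on $\F$. For a lattice profile in
$d\geq3$ with $\rho<1$, and for any transient sequence with $q=0$, we have for
every fixed $j$
\[
 \lim_{N\to\infty}N\lambda_j=-\frac a2\Big(j-1+\frac1\beta\Big)-\frac b4 .
\]
\end{thm}

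The condition $\rho<1$ cannot be weakened. To say this in a way that does not
depend on how $Y_n$ is normalised, we use the purities
\[
 \mathsf p_n=\frac{\Tr\left[(Y_n^*Y_n)^2\right]}{(\Tr Y_n^*Y_n)^2},\qquad
 \mathsf p^\beta_t=\frac{\sum_ix_i(t)^2}{\gamma(\bPhi_t^\beta)^2},
\]
with the convention $0/0=1$. Under the hypotheses of Theorem~\ref{thm:main}, the
process $(\mathsf p_{\lfloor tN\rfloor})_{t\geq0}$ converges in law, locally
uniformly, to $(\mathsf p^\beta_{at})_{t\geq0}$.

\begin{thm}\label{thm:sharp}
Consider a lattice profile with $\rho\geq1$; this includes every lattice profile
in $d\leq2$. Then $N\lambda_1\to-\infty$, and
$\sigma_1(Y_{\lfloor tN\rfloor})^2/N\to0$ in probability for every $t>0$.
Moreover, there is no $a\in[0,\infty)$ for which
$(\mathsf p_{\lfloor tN\rfloor})_{t\geq0}$ converges in law, locally uniformly,
to $(\mathsf p^\beta_{at})_{t\geq0}$.
\end{thm}

\begin{cor}\label{cor:examples}
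\textup{(i)} Let $p$ be uniform on the six neighbours of the origin in $\Z^3$,
and let $L$ be odd. Theorem~\ref{thm:main} applies to complex Gaussian entries,
with $a=1.36\ldots$ and $b=0.70\ldots$, and to uniform $\pm1$ entries.
Theorem~\ref{thm:sharp} applies to real Gaussian entries.

\textup{(ii)} Let $P$ be convolution on $(\Z/L\Z)^d$ with the uniform law on
$\{-W,\dots,W\}^d$, where $2W+1\leq L$. Suppose that $W\gg\sqrt L$ if $d=1$,
$W\gg\sqrt{\log L}$ if $d=2$, and $W\to\infty$ if $d\geq3$. Then
Theorem~\ref{thm:main} holds for every $\omega$, and Theorem~\ref{thm:lyapunov}
for every $\omega$ with a bounded density, with $a=1$ and $b=0$. The same is true
for $P=\Pi$.
\end{cor}

\begin{proof}
In (i), $s=1/6$ and $q=0.34053\ldots$ is P\'olya's return probability. The three
values of $\rho$ are $2q=0.681\ldots$, $3q-1/3=0.688\ldots$ and $3q=1.021\ldots$.
In (ii), the profiles are transient with $q=s=0$, by Lemma~\ref{lem:walks}.
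\end{proof}

The case $P=\Pi$ gives the edge part of Ahn's conjecture for i.i.d.\ entries
with slightly more than four moments.

\subsection{On the proof}

We start from the observation in \cite{AL} that reciprocal evaluations on the
negative axis determine laws on $\mathscr E_+$ and are Laplace transforms of
Gaussian quadratic forms; compare \cite{OV}. This reduces Theorem~\ref{thm:main}
to a limit theorem for the Gram matrix $\Gamma_n=\Psi^*Y_n^*Y_n\Psi$ of finitely
many vectors. This matrix is a martingale, so only its bracket has to be found.
The bracket is determined by two expectations,
\[
 \E\|Y_n\psi\|^4\qquad\text{and}\qquad\E\|Y_n\psi\wedge Y_n\phi\|^2 .
\]
They are described by two random walks, rewarded on meeting in the first case and
killed in the second. Their exponential rates on the time scale $N$ are
$\alpha a+b$ and $b-a$, which explains \eqref{eq:ab}. For dense Gaussian factors
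the limiting diffusion of $\Gamma_n$ appears in \cite{LNR}. The passage from a
large torus to a diffusion at times of the order of the volume is in the spirit
of the finite system scheme \cite{CGS}.

For Gaussian entries, $|Y_n\psi(x)|^2$ is the partition function of a directed
polymer with weights $|\omega|^2$, and $\rho<1$ is the $\mathrm L^2$ condition of
\cite{IS,Bolthausen}. The link between sparse products and polymers goes back to
\cite{CookDerrida}. High moments of such a partition function typically grow
exponentially on a microscopic time scale, so we avoid the method of moments.
The main estimate, Proposition~\ref{prop:moment}, bounds a moment of order just
above four throughout $\rho<1$. For polymers, gains of this kind come from
hypercontractivity \cite{CSZ}. For general $\omega$ we use the sharp smoothness
inequality of $\mathrm L^p$ and a positivity property of the renewal equation.
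Theorem~\ref{thm:lyapunov} needs in addition a negative moment of $\det\Gamma_n$,
uniformly over all initial vectors, however localised.

\subsection{Beyond the threshold}

Theorem~\ref{thm:sharp} concerns the time scale $N$. We do not identify what
happens on shorter scales when $\rho\geq1$. If the polymer is still in weak
disorder, its heavy tails suggest a limit with jumps. We also make no claim about
the bulk of the spectrum.

\section{Gram diffusions and reciprocal probes}

We write $\|\cdot\|$ for Euclidean and operator norms, $\|\cdot\|_\HS$ for the
Hilbert--Schmidt norm and $\|\cdot\|_p$ for the norm of $\mathrm L^p(\PP)$.
Constants $C,c>0$ depend neither on $N$ nor on initial vectors, and estimates are
asserted for all large $N$. For $\Psi\in\F^{N\times m}$, including a single
vector, put
\[
 \cI(\Psi)=\sum_x\Big(\sum_j|\Psi(x,j)|^2\Big)^2 .
\]
The symbols $\mathsf Z,\mathsf Z_1,\mathsf Z_2,\dots$ denote independent standard
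Gaussian vectors in $\F^N$, independent of all matrices. For a deterministic
self-adjoint $E$,
\begin{equation}\label{eq:wick}
 \E(\mathsf Z^*E\mathsf Z)^2=(\Tr E)^2+\alpha\|E\|_\HS^2 .
\end{equation}

\subsection{The Gram diffusion}

In this section $a>0$ and $b\geq0$ are arbitrary.

\begin{defn}
An $(a,b)$-Gram diffusion is a continuous local martingale $\Gamma$ with values
in the positive semidefinite $m\times m$ matrices over $\F$ such that, for every
self-adjoint $U$,
\begin{equation}\label{eq:bracket}
 \dd[\Tr U\Gamma]_t=
 \left(\alpha a\Tr(U\Gamma_tU\Gamma_t)+b(\Tr U\Gamma_t)^2\right)\dd t .
\end{equation}
\end{defn}

The next lemma gives uniqueness and the growth rate of volumes.

\begin{lem}\label{lem:gram}
If $\Gamma_0$ is invertible, then $\Gamma$ stays invertible and its law is
determined by that of $\Gamma_0$. The process $\log\det\Gamma_t-\log\det\Gamma_0$
is a Brownian motion with variance rate $\alpha am+bm^2$ and drift
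\[
 -\vartheta_m=-\frac m2\big(a(m-1+\alpha)+b\big).
\]
\end{lem}

\begin{proof}
On the open cone the covariance \eqref{eq:bracket} is smooth and positive
definite, so it has a smooth square root. This gives uniqueness up to the exit
time. Before that time, It\^o's formula shows that $\log\det\Gamma$ has the stated
variance rate and has drift $-\frac12\sum_U(\alpha a\Tr U^2+b(\Tr U)^2)$, where
$U$ runs over an orthonormal basis of self-adjoint matrices. Such a basis has
$m+m(m-1)/\alpha$ elements, so the drift is $-\vartheta_m$. Hence $\det\Gamma$
does not reach zero in finite time.
\end{proof}

\subsection{From Gram matrices to entire functions}

The following proposition replaces the infinite-dimensional problem by
finite-dimensional ones.

\begin{prop}\label{prop:transfer}
The limit in Definition~\ref{def:limit} exists, and for each $t>0$ almost surely
$x_i(t)>0$ for all $i$. Moreover, let $\mathbf H$ be any sequence of continuous
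positive semidefinite $N\times N$ processes with $\mathbf H_0=I/N$, and suppose
that:
\begin{enumerate}
\item[\textup{(i)}] for some $p>2$ and all $t,t'\leq T<\infty$, we have
$\|\mathsf Z^*(\mathbf H_t-\mathbf H_{t'})\mathsf Z\|_p\leq C_T|t-t'|^{1/2}$;
\item[\textup{(ii)}] for each $m$, the process
$(\mathsf Z_i^*\mathbf H_t\mathsf Z_j)_{i,j\leq m}$ converges in law to the
$(a,b)$-Gram diffusion started from $I$.
\end{enumerate}
Then $\det(I-z\mathbf H_t)\to\bPhi^\beta_{at}(\mathsf M_tz)$ in law in
$C(\R_+;\mathscr E_+)$.
\end{prop}

\begin{proof}
The topology of $\mathscr E_+$ is that of coordinatewise convergence of
$(\mathbf x,\gamma)$, and the sets $\{\gamma\leq R\}$ are compact
\cite[Section~2.1]{AL}. Since $x_i\leq\gamma/i$, it is also the topology induced
by $\ell^2\times\R$. The coordinates of $\det(I-z\mathbf H_t)$ are the
eigenvalues and the trace of $\mathbf H_t$. By the Hoffman--Wielandt inequality,
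\eqref{eq:wick} and conditional Jensen, their increments in $\ell^2\times\R$
satisfy the bound in (i). Kolmogorov's criterion gives tightness.

For $\zeta_j>0$ and $t_j\geq0$, Gaussian integration gives
\[
 \E\prod_{j=1}^m\det(I+\zeta_j\mathbf H_{t_j})^{-1/\alpha}
 =\E\exp\Big(-\frac1\alpha\sum_{j=1}^m\zeta_j\,
 \mathsf Z_j^*\mathbf H_{t_j}\mathsf Z_j\Big).
\]
By (ii) the right side has a limit depending only on $(\beta,a,b)$. The functions
$\Phi\mapsto\prod_j\Phi_{t_j}(-\zeta_j)^{-1/\alpha}$ on path space are bounded,
continuous and closed under multiplication, and countably many of them separate
points. They therefore determine laws. So $\det(I-z\mathbf H_t)$ has a limit in
law which depends only on $(\beta,a,b)$.

Now take $\mathbf H^\circ=\mathbf Y^*\mathbf Y/N$. It\^o's formula gives
$\dd\mathbf H^\circ=2^{-1/2}N^{-1}\mathbf Y^*(\dd\mathbf B+\dd\mathbf B^*)\mathbf Y$.
Hence $(\mathsf Z_i^*\mathbf H^\circ_t\mathsf Z_j)$ is a $(1,0)$-Gram diffusion.
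Its initial value tends to $I$, and \eqref{eq:bracket} is invariant under
congruence, so (ii) holds. Its diagonal entries are geometric Brownian motions,
so (i) holds. Thus $\bPhi^\beta$ exists. In the same way
$\mathsf M_t\mathbf H^\circ_{at}$ satisfies (i) and (ii) with parameters $(a,b)$,
which identifies the general limit.

Finally fix $t>0$. Given $\mathbf H_t^\circ$, with coordinates
$(\mathbf x,\gamma)$, the matrix $(\mathsf Z_i^*\mathbf H_t^\circ\mathsf Z_j)$ has
the law of $\gamma I+\sum_kx_k(\mathsf z_k\mathsf z_k^*-I)$, where the
$\mathsf z_k$ are independent standard Gaussian vectors in $\F^m$. This expression
is $\mathrm L^2$-continuous in $(\mathbf x,\gamma)$. So the $(1,0)$-Gram diffusion
at time $t$ has the law of $\mathsf d(t)I+\sum_kx_k(t)\mathsf z_k\mathsf z_k^*$.
By Lemma~\ref{lem:gram}, $m^{-1}\log\det\Gamma_t\to-\infty$ in probability as
$m\to\infty$, which forces $\mathsf d(t)=0$. Invertibility of $\Gamma_t$ then
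forces $x_m(t)>0$.
\end{proof}

\section{Collisions and moments}

\subsection{Random-walk preliminaries}

Our walks jump from $y$ to $x$ with probability $P(x,y)$. Put
$Q_k=(P^k)^{\mathsf T}P^k$. Then $Q_k(x,y)$ is the probability that independent
walks from $x$ and $y$ coincide at time $k$, and $Q_k(x,y)\leq Q_k(x,x)=g_k$. Let
$q_k$ be the probability that two walks from the same site first meet again at
time $k$, and put $s_N=g_1=q_1$. For any sequence write
$\hat f(z)=\sum_{k\geq1}f_kz^k$, and let $\preceq$ denote coefficientwise order.
The meeting times form a renewal process, so
\[
 (1+\hat g)(1-\hat q)=1 .
\]

\begin{lem}\label{lem:walks}
For transient profiles we have $q_k\leq g_k\leq C/k+1/N$, $s\leq q$, and
\begin{equation}\label{eq:green}
 \hat g(\ee^{-\mu/N})\longrightarrow G+1/\mu\qquad(\mu>0).
\end{equation}
Lattice profiles in $d\geq3$ are transient, with the values of $q$ and $s$ defined
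on $\Z^d$. The profiles of Corollary~\ref{cor:examples}\textup{(ii)} are transient
with $q=s=0$.
\end{lem}

\begin{proof}
The numbers $\bar g_k=g_k-1/N=N^{-1}\|(P-\Pi)^k\|_\HS^2$ satisfy
$0\leq\bar g_{k+j}\leq\ee^{-j/\mathfrak t_N}\bar g_k$. So they decrease, which
gives $\bar g_k\leq C/k$, and their sum over $k>\sqrt{N\mathfrak t_N}$ tends to
zero, which gives \eqref{eq:green}. Hence $\hat q(\ee^{-\mu/N})\to q$ as
$N\to\infty$ and then $\mu\to\infty$. Since $s_Nz\leq\hat q(z)$, we get $s\leq q$.

For a convolution profile let $\varphi$ be the squared modulus of the Fourier
transform of the step law, as a function on $\R^d/\Z^d$. Then
\[
 \mathfrak t_N=\max_{\theta\neq0}\frac1{1-\varphi(\theta)},\qquad
 \sum_{k\geq1}\bar g_k=\frac1N\sum_{\theta\neq0}
 \frac{\varphi(\theta)}{1-\varphi(\theta)},\qquad\theta\in L^{-1}\Z^d/\Z^d .
\]
In the lattice case, $F=\{\varphi=1\}$ is a group of order $h$ and
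$1-\varphi\geq c\operatorname{dist}(\cdot,F)^2$. By coprimality, for $\theta\ne0$
the set $\theta-F$ consists of nonzero points of $(hL)^{-1}\Z^d/\Z^d$. So
$\mathfrak t_N\leq CL^2$, and the points within distance $\delta$ of $F$
contribute $O(\delta^{d-2})$ to the second expression. It therefore converges to
$\int\varphi/(1-\varphi)$. This is the expected number of meetings on $\Z^d$ at
positive times, namely $q/(1-q)$.

In the band case $1-\varphi(\theta)\geq c\min(1,W^2|\theta|^2)$. So
$\mathfrak t_N\leq CL^2/W^2$, and
\[
 \sum_{k\geq1}\bar g_k\leq CW^{-d}+CL^{2-d}W^{-2}
 \sum_{j\in\Z^d,\ 0<|j|\leq L/W}|j|^{-2}.
\]
This is $O(L/W^2)$, $O(W^{-2}\log L)$ and $O(W^{-d})$ for $d=1$, $d=2$ and
$d\geq3$ respectively. The case $P=\Pi$ is immediate.
\end{proof}

\subsection{Exact identities}

The identities of this subsection hold for every profile. The first expresses
volumes through non-colliding walks. For an $m$-element set $S$ of sites, let
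$\Psi_S$ be the corresponding $m\times m$ submatrix of $\Psi$. Let
$P^{(m)}_n(S',S)$ be the probability that $m$ independent walks started from $S$
do not meet up to time $n$ and occupy $S'$ at time $n$.

\begin{lem}\label{lem:minors}
The minors $\det(Y_n)_{S',S}$ are orthogonal in $\mathrm L^2$, with squared norms
$P_n^{(m)}(S',S)$. In particular,
\[
 \E\det(\Psi^*Y_n^*Y_n\Psi)=\sum_{S,S'}P_n^{(m)}(S',S)|\det\Psi_S|^2
 \leq\det\Psi^*\Psi .
\]
\end{lem}

\begin{proof}
By Cauchy--Binet, a minor is a signed sum over families of $m$ paths which never
meet. Distinct families give distinct square-free monomials in the
$\omega_k(x,y)$, and these monomials are orthonormal.
\end{proof}

Next fix $\psi\in\F^N$ and put $\psi_k=Y_k\psi$ and $f=|\psi|^2$. Let
$\mathscr F_k=\sigma(X_1,\dots,X_k)$, and define functions of the site $x$ by
\[
 V_k=P|\psi_{k-1}|^2,\qquad D_k=|\psi_k|^2-V_k,\qquad
 S_k(x)=\sum_yP(x,y)^2|\psi_{k-1}(y)|^4 .
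\]
Given $\mathscr F_{k-1}$, the variables $D_k(x)$ are independent and centred, and
\begin{equation}\label{eq:U}
 U_k:=\E\left[|\psi_k|^4\mid\mathscr F_{k-1}\right]
 =(1+\alpha)V_k^2+\kappa S_k\geq V_k^2 .
\end{equation}
Revealing one row at a time, we obtain the martingale decompositions
\begin{equation}\label{eq:duhamel}
 V_n=P^nf+\sum_{k=1}^{n-1}P^{n-k}D_k,\qquad
 \|\psi_n\|^2=\|\psi\|^2+\sum_{k=1}^n\sum_xD_k(x).
\end{equation}
Put $e_k=\|P^kf\|^2$ and, for an exponent $r\in[1,r_0]$,
\[
 u_k=\sum_x\big\||\psi_k(x)|^4\big\|_r,\qquad
 v_k=\sum_x\big\|V_k(x)^2\big\|_r,\qquad
 w_k=\sum_x\big\|D_k(x)^2\big\|_r .
\]
Note that $u_0=\cI(\psi)$ and $\E\cI(\psi_k)\leq u_k$.

\begin{lem}\label{lem:exact}
For $r=1$ we have $\Var\|\psi_n\|^2=w_1+\dots+w_n$, and
\begin{equation}\label{eq:exact}
 \big(1-(1+\alpha)\hat q-\kappa s_Nz\big)\hat w
 =(1-\hat q)\big((\alpha+\kappa s_Nz)\hat e+\kappa s_Nu_0z\big).
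\end{equation}
Moreover, with $H=Y_n^*Y_n$,
\begin{equation}\label{eq:phases}
 \E\|\psi_n\|^4=\E\Big(\sum_xf(x)H_{xx}\Big)^2
 +\alpha\sum_{x\neq y}f(x)f(y)\,\E|H_{xy}|^2 .
\end{equation}
\end{lem}

\begin{proof}
Orthogonality in \eqref{eq:duhamel} gives the variance and
$\hat v=\hat e+\hat g\hat w$. By \eqref{eq:U},
$v_k+w_k=u_k=(1+\alpha)v_k+\kappa s_Nu_{k-1}$. Eliminating $\hat u$ and $\hat v$
and multiplying by $1-\hat q$ gives \eqref{eq:exact}. In particular
$\E\|\psi_n\|^4$ depends only on $f$. Multiply the coordinates of $\psi$ by
independent uniform elements of the unit sphere of $\F$ and average, to obtain
\eqref{eq:phases}.
\end{proof}

\subsection{A moment of order above four}

We use the following inequality \cite{Rio}: if $p\geq2$ and
$\mathsf X,\mathsf Y\in\mathrm L^p$ are real with
$\E[\mathsf Y\mid\mathsf X]=0$, then
\begin{equation}\label{eq:rio}
 \|\mathsf X+\mathsf Y\|_p^2\leq\|\mathsf X\|_p^2+(p-1)\|\mathsf Y\|_p^2 .
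\end{equation}
Its constant tends to one as $p\downarrow2$. This is what allows the next
estimate to reach the threshold.

\begin{prop}\label{prop:moment}
Suppose that the profiles are transient and $\rho<1$. There is $r\in(1,r_0]$ such
that, for every $T$, all $\psi$ and $0\leq n'<n\leq TN$,
\begin{gather}
 u_n\leq C_T\min\Big\{\cI(\psi),\frac{\|\psi\|^4}n\Big\},\qquad
 \sum_{k=1}^nu_k\leq C_T\|\psi\|^4\sum_{k=1}^ng_k,\label{eq:ubound}\\
 \big\|\,\|\psi_n\|^2-\|\psi_{n'}\|^2\big\|_{2r}^2
 \leq C\sum_{n'<k\leq n}u_k .\label{eq:increments}
\end{gather}
\end{prop}

\begin{proof}
We may assume $\|\psi\|=1$.

\emph{Step 1: approximate versions of the exact identities.} In this step $o(1)$
refers to $r\downarrow1$ and is uniform in $N,k,x,\psi$. For a unit vector
$(c_y)$, the variable $\chi=|\sum_yc_y\omega_y|^2$ is bounded in
$\mathrm L^{2r_0}$ by the Marcinkiewicz--Zygmund inequality. H\"older's
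inequality then gives $\|\chi^2\|_r\leq\E\chi^2+o(1)$, and the same for
$(\chi-1)^2$. Apply this given $\mathscr F_{k-1}$. At each site,
\[
 \big\||\psi_k|^4\big\|_r\leq\|U_k\|_r+o(1)\|V_k^2\|_r,\qquad
 \|D_k^2\|_r\leq\|U_k-V_k^2\|_r+o(1)\|V_k^2\|_r .
\]
Also $\|V_k^2\|_r\leq\|U_k\|_r\leq\||\psi_k|^4\|_r$. For nonnegative variables,
$\sum_iF_i^r\leq(\sum_iF_i)^r$ gives the reverse triangle inequality
\begin{equation}\label{eq:reverse}
 \|F_1\|_r+\dots+\|F_j\|_r\leq j^{1-1/r}\|F_1+\dots+F_j\|_r .
\end{equation}
Applied to $U_k-V_k^2$ and $V_k^2$, it yields
\begin{equation}\label{eq:vw}
 v_k+w_k\leq(1+o(1))u_k .
\end{equation}
Together with \eqref{eq:duhamel} and \eqref{eq:rio}, this proves
\eqref{eq:increments}.

We next claim that $\sum_x\|S_k(x)\|_r=(s_N+o(1))u_{k-1}$. The upper bound is
the triangle inequality. For the lower bound put $\delta=r-1$, and keep in
$S_k(x)$ only the at most $1/\delta$ terms with $P(x,y)\geq\delta$. By
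\eqref{eq:reverse}, the sum over $x$ is at least
$\delta^{1-1/r}(s_N-\delta)u_{k-1}$, which proves the claim. Now apply the
triangle inequality to \eqref{eq:U} if $\kappa\geq0$, and apply
\eqref{eq:reverse} to $U_k+|\kappa|S_k=(1+\alpha)V_k^2$ if $\kappa<0$. In both
cases,
\[
 (1-o(1))u_k\leq(1+\alpha)v_k+(\kappa s_N+o(1))u_{k-1}.
\]
For $k=1$ we use instead $u_1\leq Ce_1$. Finally, \eqref{eq:duhamel} and
\eqref{eq:rio} give $\hat v\preceq\hat e+(2r-1)\hat g\hat w$. In view of
\eqref{eq:vw}, for every $\varepsilon\in(0,1)$ there is therefore $r>1$ with
\begin{align}
 (1+\hat g)\hat v&\preceq\hat e+(1+\varepsilon)\hat g\hat u,\label{eq:first}\\
 (1-\varepsilon)\hat u&\preceq(1+\alpha)\hat v
 +(\kappa s_N+\varepsilon)z\hat u+C\hat e .\label{eq:second}
\end{align}

\emph{Step 2: solving the inequalities.} Define the formal power series
\[
 \hat\pi=\frac{(1+\alpha)(1+\varepsilon)\hat q+(\kappa s_N+\varepsilon)z}
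 {1-\varepsilon},\qquad R=\sum_{k\geq0}R_kz^k=\frac1{1-\hat\pi}.
\]
Since $q_1=s_N$ and $1+\alpha+\kappa=\E|\omega|^4\geq1$, we have
\begin{equation}\label{eq:order}
 0\preceq\hat q\preceq(1+\alpha)\hat q+\kappa s_Nz\preceq\hat\pi .
\end{equation}
It follows that $R\succeq0$ and
\begin{equation}\label{eq:positive}
 0\preceq1+R(\hat\pi-\hat q)=R(1-\hat q)\preceq R .
\end{equation}
Let $\hat\ell\succeq0$ be the difference of the two sides of \eqref{eq:first}.
Multiplying by $1-\hat q$ gives the identity
$\hat v=(1-\hat q)(\hat e-\hat\ell)+(1+\varepsilon)\hat q\hat u$. Inserting it in
\eqref{eq:second}, we get
\[
 (1-\hat\pi)\hat u\preceq\frac{1+\alpha}{1-\varepsilon}
 (1-\hat q)(\hat e-\hat\ell)+C\hat e .
\]
Multiply by $R$. By \eqref{eq:positive} the term containing $\hat\ell$ can be
dropped, and
\begin{equation}\label{eq:Re}
 \hat u\preceq CR\,\hat e .
\end{equation}

\emph{Step 3: the renewal sequence.} By \eqref{eq:green},
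$\hat\pi(\ee^{-\mu/N})\to\rho$ as $N\to\infty$, then $\mu\to\infty$ and
$\varepsilon\to0$. Fix $\varepsilon$ and $\mu_0$ with
$\lim_N\hat\pi(\ee^{-\mu_0/N})<1$, and then fix $r$. We obtain
\begin{equation}\label{eq:Rsum}
 \sum_{k\leq TN}R_k\leq C_T .
\end{equation}
For $k\leq TN$, Lemma~\ref{lem:walks} gives $k\pi_k\leq C_T$. The identity
$zR'=R^2z\hat\pi'$ then gives $kR_k\leq C_T$. We have $e_k\leq\|f\|^2=\cI(\psi)$,
and $e_k\leq g_k$ by convexity. Hence $ke_k$ and $\sum_{j\leq k}e_j$ are bounded
for $k\leq TN$. All the bounds in \eqref{eq:ubound} now follow from \eqref{eq:Re};
for the bound $C_T/n$, write $nR_{n-k}e_k=(n-k)R_{n-k}e_k+R_{n-k}ke_k$.
\end{proof}

From now on $r$ denotes this exponent whenever $\rho<1$.

\section{Universality}

In this section the profiles are transient and $\rho<1$. We first compute the two
rates which determine the bracket.

\begin{lem}\label{lem:rates}
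Let $\psi,\phi\in\F^N$ satisfy $\cI(\psi)+\cI(\phi)=O(1/N)$, and let $n/N\to t$.
Then
\[
 \E\|Y_n\psi\|^4=\ee^{(\alpha a+b)t}\|\psi\|^4+o(1),\qquad
 \E\|Y_n\psi\wedge Y_n\phi\|^2=\ee^{(b-a)t}\|\psi\wedge\phi\|^2+o(1).
\]
\end{lem}

\begin{proof}
The norms of $\psi$ and $\phi$ are bounded by Cauchy--Schwarz. The left sides are
at most $C\|\psi\|^4$ and $\|\psi\wedge\phi\|^2$. Passing to subsequences, we may
thus assume $\|\psi\|=1$ in the first claim and $\|\psi\wedge\phi\|\geq c$ in the
second. From \eqref{eq:ab},
\[
 \alpha a+b=\frac{(1-q)(\alpha+\kappa s)}{1-\rho}
 =\frac{\alpha+\kappa s}{1-\kappa s-(\alpha+\kappa s)G},\qquad
 a-b=1-q=\frac1{1+G}.
\]

Put $z=\ee^{-\mu/N}$ with $\mu\geq\mu_0$. Since
$0\leq e_k-1/N\leq\ee^{-k/\mathfrak t_N}\cI(\psi)$, we have $\hat e(z)\to1/\mu$.
By \eqref{eq:order} and the choice of $\mu_0$, the series in
Lemma~\ref{lem:exact} converge at $z$. Then \eqref{eq:exact} and \eqref{eq:green}
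give
\[
 \hat w(z)\longrightarrow
 \frac{(\alpha+\kappa s)/\mu}{1-\kappa s-(\alpha+\kappa s)(G+1/\mu)}
 =\frac{\alpha a+b}{\mu-(\alpha a+b)} .
\]
The continuity theorem for Laplace transforms of positive measures
\cite[XIII.1]{Feller} gives $\sum_{k\leq n}w_k\to\ee^{(\alpha a+b)t}-1$. This is
the first claim.

By Lemma~\ref{lem:minors}, the second expectation is
$\|\psi\wedge\phi\|^2\,\PP(\tau>n)$. Here $\tau$ is the first meeting time of two
walks with initial law $\nu(x,y)\propto|\psi(x)\phi(y)-\psi(y)\phi(x)|^2$. Let
$m_k=\sum_{x,y}\nu(x,y)Q_k(x,y)$. We have $\nu\leq Cf\otimes f$, where now
$f=|\psi|^2+|\phi|^2$ and $\|f\|^2\leq C/N$. So $m_k\leq C/N$, and
\[
 |Nm_k-1|\leq C\|Q_k-\Pi\|_\HS\leq C\|(P-\Pi)^k\|\,\|(P-\Pi)^k\|_\HS
 \leq C\ee^{-k/(2\mathfrak t_N)}\sqrt{N/k}.
\]
Dominated convergence gives $\hat m(z)\to1/\mu$. Decomposing at the first meeting,
\[
 \E z^\tau=\frac{\hat m(z)}{1+\hat g(z)}\longrightarrow\frac1{1+(1+G)\mu}.
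\]
Thus $\tau/N$ converges to an exponential variable of rate $a-b$.
\end{proof}

For $\Psi\in\F^{N\times m}$ put $\Psi_n=Y_n\Psi$ and $\Gamma_n=\Psi_n^*\Psi_n$,
and interpolate $\Gamma$ linearly between integers.

\begin{prop}\label{prop:gram}
Fix $m$, and let $\Psi$ be deterministic with $\Psi^*\Psi\to I$. Then
$(\Gamma_{tN})_{t\geq1}$ is tight, and every limit point is an $(a,b)$-Gram
diffusion on $[1,\infty)$. If also $\cI(\Psi)=O(1/N)$, then
$(\Gamma_{tN})_{t\geq0}$ converges in law to the $(a,b)$-Gram diffusion started
from $I$.
\end{prop}

\begin{proof}
Let $t_0=1$ in the first case and $t_0=0$ in the second. Apply
Proposition~\ref{prop:moment} to linear combinations of the columns of $\Psi$ and
polarise. For $t_0\leq t<t'\leq T$ we get
\[
 \|\Gamma_{t'N}-\Gamma_{tN}\|_{2r}\leq C|t'-t|^{1/2},\qquad
 \|\Gamma_{tN}\|_{2r}\leq C,\qquad \E\cI(\Psi_{\lfloor tN\rfloor})\leq C/N .
\]
So the processes are tight, and quadratic polynomials in their entries are
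uniformly integrable. Every limit point $\Gamma$ is a continuous martingale.

For $u,v\in\F^m$ write $\Gamma^{uv}=u^*\Gamma v$. Since
$N\cI(\Psi_{\lfloor tN\rfloor})$ is tight, Lemma~\ref{lem:rates} and the Markov
property give
\[
 \E\big[(\Gamma^{uu}_{\lfloor t'N\rfloor})^2\mid\mathscr F_{\lfloor tN\rfloor}\big]
 -\ee^{(\alpha a+b)(t'-t)}(\Gamma^{uu}_{\lfloor tN\rfloor})^2\longrightarrow0
\]
in probability, and hence in $\mathrm L^1$. Thus
$\ee^{-(\alpha a+b)t}(\Gamma_t^{uu})^2$ is a martingale in the limit. Put
\[
 \mathsf S=\Gamma^{uu}\Gamma^{vv}+\alpha|\Gamma^{uv}|^2,\qquad
 \mathsf A=\Gamma^{uu}\Gamma^{vv}-|\Gamma^{uv}|^2 .
\]
Replacing $u$ by $u+\epsilon v$ and averaging $\epsilon$ over the unit sphere of
$\F$ shows that $\ee^{-(\alpha a+b)t}\mathsf S_t$ is a martingale. The second part
of Lemma~\ref{lem:rates} shows in the same way that $\ee^{(a-b)t}\mathsf A_t$ is a
martingale. Since
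$\Gamma^{uu}\Gamma^{vv}=(\mathsf S+\alpha\mathsf A)/(1+\alpha)$, we obtain
\[
 \dd[\Gamma^{uu},\Gamma^{vv}]_t=
 \big(\alpha a|\Gamma_t^{uv}|^2+b\,\Gamma_t^{uu}\Gamma_t^{vv}\big)\dd t .
\]
The matrices $uu^*$ span the self-adjoint matrices, so this is
\eqref{eq:bracket}. The last assertion follows from Lemma~\ref{lem:gram}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Psi=N^{-1/2}(\mathsf Z_1,\dots,\mathsf Z_m)$. Then $\Psi^*\Psi\to I$ in
probability, and all moments of $N\cI(\Psi)$ are bounded. Conditioning on $\Psi$,
Proposition~\ref{prop:moment} gives hypothesis (i) of
Proposition~\ref{prop:transfer} with $p=2r$, and Proposition~\ref{prop:gram} gives
hypothesis (ii). This proves the convergence of entire functions. The limiting
reciprocal zeros are positive at fixed positive times, so their logarithms
converge too.

Let $\mathbf w$ be the $i$th left singular vector of $Y_n$, with
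$n=\lfloor tN\rfloor$. Then
\[
 \sigma_i(Y_n)^2|\mathbf w(x)|^2\leq(Y_nY_n^*)_{xx}
 =\E\big[|Y_n\mathsf Z(x)|^2\mid Y_n\big].
\]
By Jensen's inequality and \eqref{eq:ubound},
$\E[\sigma_i(Y_n)^4\cI(\mathbf w)]\leq C\,\E\cI(\mathsf Z)\leq CN$. Since
$N/\sigma_i(Y_n)^2$ is tight, so is $N\cI(\mathbf w)$. For right singular vectors
apply this to $Y_n^*$, which is a product with profile $P^{\mathsf T}$.
\end{proof}

\section{Lyapunov exponents}

\subsection{Two auxiliary estimates}

We need a standard form of hypercontractivity. Let $\mathcal H$ be the span of
$\operatorname{Re}\omega$, $\operatorname{Im}\omega$ and $|\omega|^2-1$. Let
$\mathscr P_D$ be the span of products of at most $D$ functions from $\mathcal H$,
evaluated at distinct variables $\omega_k(x,y)$. If $F$ and $F'$ are multi-affine
of degree at most $D$ in these variables, then $F\overline{F'}\in\mathscr P_{2D}$.

\begin{lem}\label{lem:hyper}
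For $F\in\mathscr P_D$ with coefficients in any Euclidean space,
$\|F\|_{2r_0}\leq C_D\|F\|_2$ and $\PP(\|F\|\geq\|F\|_2/2)\geq c_D$.
\end{lem}

\begin{proof}
For real $F$ we prove $\|F\|_{2r_0}^2\leq C^D\|F\|_2^2$ by induction on the number
of variables. Write $F=F_0+\sum_ih_iF_i$, where $(h_i)$ is an orthonormal basis of
$\mathcal H$ in the last variable, and $F_0\in\mathscr P_D$ and
$F_i\in\mathscr P_{D-1}$ do not involve that variable. By \eqref{eq:rio},
$\|F\|_{2r_0}^2\leq\|F_0\|_{2r_0}^2+C\sum_i\|F_i\|_{2r_0}^2$, which closes the
induction. The vector case follows from the triangle inequality in
$\mathrm L^{r_0}$, and the last claim is the Paley--Zygmund inequality.
\end{proof}

For the rest of this section we assume the hypotheses of
Theorem~\ref{thm:lyapunov}. The next lemma says that vectors started far apart
stay nearly orthogonal.

\begin{lem}\label{lem:overlap}
For $x\neq y$ and $n\leq N$, the matrix $H=Y_n^*Y_n$ satisfies
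$\E|H_{xy}|^2\leq C\sum_{k=1}^nQ_k(x,y)$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:exact} to $\delta_x+\delta_y$, $\delta_x$ and $\delta_y$, and
subtract. Since \eqref{eq:exact} is linear in $(e,u_0)$,
\[
 \E\big[H_{xx}H_{yy}+\alpha|H_{xy}|^2\big]=1+\sum_{k=1}^nw_k',
\]
where $w'$ solves \eqref{eq:exact} with $e_k=Q_k(x,y)$ and $u_0=0$. By
\eqref{eq:order} and \eqref{eq:Rsum}, the last sum is at most
$C\sum_{k\leq n}Q_k(x,y)$. Lemma~\ref{lem:minors} gives
$\E[H_{xx}H_{yy}-|H_{xy}|^2]\geq1-\sum_{k\leq n}Q_k(x,y)$. Subtracting proves the
lemma.
\end{proof}

\subsection{Uniform negative moments}

Call $\Psi\in\F^{N\times m}$ a \emph{frame} if $\Psi^*\Psi=I$, and put
$\Delta_n=\det\Gamma_n$. Given $\mathscr F_k$, the ratio $\Delta_{k+n}/\Delta_k$
is distributed as $\Delta_n$ for the frame $\Psi_k\Gamma_k^{-1/2}$. We refer to
this as restarting.

\begin{prop}\label{prop:negative}
For each $m$ there is $\eta>0$ such that $\E\Delta_n^{-\eta}\leq C_T$ for all
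frames and all $n\leq TN$.
\end{prop}

\begin{proof}
\emph{Step 1: one factor.} From any $m$ distinct sites, the walks avoid each other
for one step with probability at least $c$. Indeed, on the lattice they may all
take the same step, while if $q=0$ the meeting probability is at most
$m^2s_N\to0$. So $\E\Delta_1\geq c$. Colour the sites with $m$ colours, and let $F$
be the sum of $|\det(\Psi_1)_S|^2$ over the sets $S$ containing every colour. Then
$F\leq\Delta_1$. Averaging over random colourings, we find one with
$\E F\geq c\,m!/m^m$.

Let $\omega^{(i)}$ be the vector of variables in the rows of colour $i$, and put
$F_i=\E[F\mid\omega^{(1)},\dots,\omega^{(i)}]$. Given the earlier colours, $F_i$ is
a positive semidefinite form in $\omega^{(i)}$ of trace $F_{i-1}$. So
$F_i/F_{i-1}$ is a convex combination of variables
$|\langle u,\omega^{(i)}\rangle|^2$ with $\|u\|=1$. For independent random vectors
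in $\R^\beta$, the suprema $M$ of their densities satisfy
$M(\sum_j\mathsf X_j)^{-2/\beta}\geq\ee^{-1}\sum_jM(\mathsf X_j)^{-2/\beta}$
\cite{BC}. Hence the variables $\langle u,\omega^{(i)}\rangle$ have uniformly
bounded densities. Convexity gives $\E F_i^{-1/4}\leq C\,\E F_{i-1}^{-1/4}$, and
therefore
\begin{equation}\label{eq:onestep}
 \E\Delta_1^{-1/4}\leq C .
\end{equation}
In particular every $\Gamma_n$ is almost surely invertible.
Proposition~\ref{prop:moment} gives $\PP(\|\Gamma_1-I\|>1/2)\leq C\cI(\Psi)^r$.
With $\eta_0=(1-1/r)/4$, H\"older's inequality yields
\begin{equation}\label{eq:overshoot}
 \E\big[\Delta_1^{-\eta_0};\ \|\Gamma_1-I\|>1/2\big]\leq C\cI(\Psi).
\end{equation}

\emph{Step 2: reduction to a lower bound on a probability.} We claim that the
proposition holds for a given $m$ if there are $\varepsilon,c_0\in(0,1)$ such that,
with $n_0=\lfloor\varepsilon N\rfloor$,
\begin{equation}\label{eq:survive}
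 \PP\big(\lambda_{\min}(\Gamma_{n_0})\geq c_0\big)\geq c_0
 \qquad\text{for all frames}.
\end{equation}
Let $\tau$ be the first time at which $\lambda_{\min}(\Gamma_k)<\delta:=c_0^2/2$.
By concavity, $\lambda_{\min}(\Gamma_k)$ is a nonnegative supermartingale. Hence
$\PP(\tau\leq n_0,\ \lambda_{\min}(\Gamma_{n_0})\geq c_0)\leq c_0/2$, and so
$\PP(\tau\leq n_0)\leq1-c_0/2$.

For $k<\tau$ we have $\Delta_k\geq\delta^m$ and
$\cI(\Psi_k\Gamma_k^{-1/2})\leq\delta^{-2}\cI(\Psi_k)$. Restart at each such $k$
and use \eqref{eq:overshoot} and \eqref{eq:ubound}:
\[
 \E\big[\Delta_\tau^{-\eta_0};\tau\leq n_0\big]
 \leq(\delta/2)^{-m\eta_0}+C\sum_{k<n_0}\E\cI(\Psi_k)\leq C .
\]
By H\"older's inequality there is $\eta\in(0,\eta_0)$, independent of $N$, with
$\E[\Delta_\tau^{-\eta};\tau\leq n_0]\leq1-c_0/4$. Let $\mathcal M$ be the supremum
of $\E\Delta_n^{-\eta}$ over frames and $n\leq n_0$. It is finite by
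\eqref{eq:onestep}. Restarting at $\tau$ gives
$\mathcal M\leq\delta^{-m\eta}+(1-c_0/4)\mathcal M$, so $\mathcal M\leq C$.
Restarting at multiples of $n_0$ proves the claim.

\emph{Step 3: proof of \eqref{eq:survive}.} If $q=0$,
Proposition~\ref{prop:moment} gives
$\E\|\Gamma_{n_0}-I\|^2\leq C\varepsilon+o(1)$, which suffices. If $m=1$, use
$\E\Gamma_{n_0}=1$, $\E\Gamma_{n_0}^2\leq C$ and the Paley--Zygmund inequality. It
remains to treat lattice profiles and $m\geq2$.

First let the frame consist of the coordinate vectors of a set $S$ whose points
are at mutual distance at least $\ell$. By the proposition for $m=1$, there is
$c_1>0$ such that, for each $n\leq N$, all diagonal entries of $\Gamma_n$ exceed
$c_1$ with probability at least $3/4$. For distinct $x,y\in S$ we have
$Q_k(x,y)=0$ when $k\leq c\ell$. Hence
$\sum_{k\leq n_0}Q_k(x,y)\leq\sum_{c\ell<k\leq n_0}g_k$. By Lemma~\ref{lem:walks},
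the upper limit of this sum tends to zero as $\ell\to\infty$ and
$\varepsilon\to0$. By Lemma~\ref{lem:overlap} we can fix $\ell$ and $\varepsilon$
so that, for each $n\leq n_0$, all off-diagonal entries have modulus at most
$c_1/(2m)$ with probability at least $3/4$. Writing $\delta_S$ for the wedge of the
coordinate vectors, we conclude that
\begin{equation}\label{eq:separated}
 \PP\big(\|(\wedge^mY_n)\delta_S\|^2\geq(c_1/2)^m\big)\geq\tfrac12
 \qquad(n\leq n_0).
\end{equation}

Next, with $K=m\ell$, we show that every $m$-element set $S$ has an
$\ell$-separated set $S^\sharp$ with $P_K^{(m)}(S^\sharp,S)\geq c$. Lift $S$ to a
cube of side at most $L-L/m$ in $\Z^d$. Choose distinct steps $y,y'$ in the support
of $p$, and order the points $x_i$ so that $\langle x_i,y-y'\rangle$ is
nondecreasing. Let the $i$th walk take the step $y$ for the first $i\ell$ times and
$y'$ afterwards. For $i<j$, the difference of the walks is $x_j-x_i+k(y-y')$ with
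$k\geq0$, and $k\geq\ell$ at time $K$. So they never meet, and they finish at
distance at least $\ell$. For large $L$ the same holds on the torus.

Finally let $\Psi$ be any frame, and write $Y_{n_0}=Y'Y_K$. By
Lemma~\ref{lem:minors},
\[
 \E[\Delta_{n_0}\mid Y']\geq c\sum_S|\det\Psi_S|^2\,
 \|(\wedge^mY')\delta_{S^\sharp}\|^2 .
\]
The weights $|\det\Psi_S|^2$ sum to one. By \eqref{eq:separated}, the sets $S$ for
which the last squared norm is at least $(c_1/2)^m$ have mean total weight at least
$1/2$. Their total weight is thus at least $1/4$ with probability at least $1/3$.
Given $Y'$, we have $\Delta_{n_0}\in\mathscr P_{2mK}$, so Lemma~\ref{lem:hyper}
gives $\PP(\Delta_{n_0}\geq c)\geq c$. Since $\E\Tr\Gamma_{n_0}=m$, Markov's
inequality turns this into \eqref{eq:survive}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lyapunov}]
Fix $m$ and an integer $T\geq2$. By Proposition~\ref{prop:negative} and
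$\E\Delta_n\leq1$, the variables $\log\Delta_N$ and $\log\Delta_{TN}$ are bounded
in $\mathrm L^2$, uniformly over frames. Along any sequence of frames, each limit
point in Proposition~\ref{prop:gram} is therefore invertible at time one.
Lemma~\ref{lem:gram} and uniform integrability give
$\E\log(\Delta_{TN}/\Delta_N)\to-(T-1)\vartheta_m$. Hence, for all large $N$,
\[
 \sup_{\text{frames}}\big|\E\log\Delta_{TN}+T\vartheta_m\big|\leq C,
\]
with $C$ independent of $T$. Fix such an $N$ and restart at multiples of $TN$. By
the strong law for martingale differences bounded in $\mathrm L^2$, for every frame
all limit points of $k^{-1}\log\Delta_{kTN}$ lie almost surely within $C$ of
$-T\vartheta_m$. Now $\prod_{j\leq m}\sigma_j(Y_n)^2=\|\wedge^mY_n\|^2$ lies between
the maximum and the sum of $\Delta_n$ over the finitely many coordinate frames.
Therefore
\[
 |2N(\lambda_1+\dots+\lambda_m)+\vartheta_m|\leq C/T .
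\]
Let $N\to\infty$ and then $T\to\infty$, and take differences in $m$.
\end{proof}

\section{Sharpness of the threshold}

In this section we fix a lattice profile with $\rho\geq1$. The first step is to
show that every vector fluctuates at a rate much larger than $1/N$.

\begin{lem}\label{lem:variance}
For every $A$ there is $K$ such that, for all large $N$ and all $\psi$,
\[
 \Var\|Y_K\psi\|^2\geq\frac{AK}N\|\psi\|^4 .
\]
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:exact} to the constant unit vector, for which $e_k=u_0=1/N$.
For fixed $k$ and large $N$, the number $w_k^\circ=Nw_k\geq0$ does not depend on
$N$. These numbers satisfy
\[
 \frac{1-(1+\alpha)\hat q-\kappa sz}{1-\hat q}\,(1-z)\hat w^\circ
 =(\alpha+\kappa s)z,
\]
where $\hat q$ now refers to walks on $\Z^d$. Suppose that their Ces\`aro means
were bounded. Then $(1-z)\hat w^\circ(z)$ would be bounded as $z\uparrow1$. The
fraction is eventually negative if $\rho>1$. If $\rho=1$, then $q<1$ and it tends
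to zero. Both cases contradict $\alpha+\kappa s\geq\alpha(1-s)>0$. So the Ces\`aro
means are unbounded.

Put $H=Y_K^*Y_K$, $\mathcal T=\E(\Tr H/N)^2$ and
$\mathcal O=N^{-2}\sum_{x\neq y}\E|H_{xy}|^2$. By \eqref{eq:phases} and
Lemma~\ref{lem:minors},
\[
 \mathcal T+\alpha\mathcal O=1+\frac1N\sum_{k=1}^Kw_k^\circ,\qquad
 \mathcal T-\mathcal O\geq1-\frac{K+1}N .
\]
The second bound holds because two walks with independent uniform starting points
coincide at any given time with probability $1/N$. So $\mathcal T\geq1+AK/N$ for a
suitable $K$. For any unit vector $\psi$, formula \eqref{eq:phases} and Jensen's
inequality over the translates of $f$ give
$\E\|Y_K\psi\|^4\geq\E(\sum_xf(x)H_{xx})^2\geq\mathcal T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Fix $A$, and take $K$ from Lemma~\ref{lem:variance}.

\emph{Step 1: decay of norms.} For a unit vector $\psi$ put
$\mathsf X=\|Y_K\psi\|^2\in\mathscr P_{2K}$. Since $\E\mathsf X=1$,
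\[
 1-\E\sqrt{\mathsf X}=\tfrac12\E(\sqrt{\mathsf X}-1)^2
 \geq\tfrac1{18}\E\min\{(\mathsf X-1)^2,9\}.
\]
If $\Var\mathsf X$ is below a constant depending on $K$, the moment bound of
Lemma~\ref{lem:hyper} shows that the right side is at least $\Var(\mathsf X)/36$.
Otherwise the probability bound of that lemma shows that it is at least $c_K$. In
both cases $\E\sqrt{\mathsf X}\leq1-AK/(36N)$ for large $N$. Iterating,
\[
 c\,\E\sigma_1(Y_n)\leq\E\|Y_n\mathsf Z\|
 \leq\sqrt N\exp\Big(-\frac{AK}{36N}\Big\lfloor\frac nK\Big\rfloor\Big).
\]
As $A$ is arbitrary, the first two assertions follow.

\emph{Step 2: growth of purity.} We show that there is $\delta=\delta(K)>0$ such
that
\begin{equation}\label{eq:purity}
 \E[\mathsf p_{n+K}-\mathsf p_n\mid\mathscr F_n]\geq\frac{AK}{24N}
 \qquad\text{on }\{\mathsf p_n\leq\delta\}.
\end{equation}
Condition on $\mathscr F_n$, write $Y_{n+K}=Y'Y_n$, and put
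\[
 \varrho=\frac{Y_nY_n^*}{\Tr Y_nY_n^*},\qquad
 E=\varrho^{1/2}(Y'^*Y'-I)\varrho^{1/2},\qquad
 \epsilon=\Tr E,\qquad \varsigma^2=\E\|E\|_\HS^2 .
\]
Then $\E E=0$, $\mathsf p_n=\|\varrho\|_\HS^2$ and
$\mathsf p_{n+K}=\|\varrho+J\|_\HS^2$, where $(1+\epsilon)J=E-\epsilon\varrho$. If
$\epsilon=-1$, we choose $J$ so that $\varrho+J$ is a rank-one projection.

By Lemma~\ref{lem:minors}, $\E\wedge^2(Y'^*Y')\leq I$. Hence
$\E[(1+\epsilon)^2-\|\varrho+E\|_\HS^2]\leq1-\mathsf p_n$, that is,
$\E\epsilon^2\leq\varsigma^2$. With $\psi=\varrho^{1/2}\mathsf Z$,
formula~\eqref{eq:wick} gives
\[
 \E\epsilon^2+\alpha\varsigma^2=\E\Var\big(\|Y'\psi\|^2\mid\psi\big).
\]
The right side is at least $AK/N$ by Lemma~\ref{lem:variance}. It is at most
$C_K\E\cI(\psi)\leq3C_K\mathsf p_n$, because $w_k\leq u_k\leq Cu_{k-1}$ in
Lemma~\ref{lem:exact}. Thus $AK/(3N)\leq\varsigma^2\leq C_K'\delta$. By
Lemma~\ref{lem:hyper} and the inequalities of H\"older and Chebyshev,
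\[
 \E\big[\|E\|_\HS^2;\ |\epsilon|>1/10\big]\leq C_K\varsigma^{2}\varsigma^{2-2/r_0}.
\]
Also $\E\|\epsilon\varrho\|_\HS^2\leq\delta\varsigma^2$. Restricting to
$\{|\epsilon|\leq1/10\}$, we get $\E\|J\|_\HS^2\geq\varsigma^2/2$ for small
$\delta\leq1/16$. Since $\E J=-\E[\epsilon J]$,
\[
 \E\mathsf p_{n+K}-\mathsf p_n=\E\|J\|_\HS^2-2\E[\epsilon\Tr\varrho J]
 \geq\tfrac12\E\|J\|_\HS^2-2\delta\varsigma^2\geq\varsigma^2/8 .
\]
This proves \eqref{eq:purity}.

\emph{Step 3: comparison with the limit.} Suppose that the purity converges to
$\mathsf p^\beta_{at}$, and put $\mathsf p_t^*=\sup_{t'\leq at}\mathsf p^\beta_{t'}$.
Sum \eqref{eq:purity} along multiples of $K$, stopping at time $tN$ or when the
purity first exceeds $\delta$. Letting $N\to\infty$ gives
\[
 \E\mathsf p_t^*\geq\frac{At}{24}\,\PP(\mathsf p_t^*<\delta).
\]
On the other hand, the martingale $\mathbf H^\circ$ from
Proposition~\ref{prop:transfer} satisfies
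$\E\|\mathbf H_t^\circ-I/N\|_\HS^2+\E(\Tr\mathbf H_t^\circ-1)^2\leq Ct$ for
$t\leq1$, by \eqref{eq:wick} and hypothesis (i). Its purity is at most
$4\|\mathbf H^\circ\|_\HS^2+\mathbf 1\{\Tr\mathbf H^\circ<1/2\}$. Doob's
inequality therefore gives $\E\mathsf p_t^*\leq Cat$ for small $t$. Dividing by $t$
and letting $t\downarrow0$, we obtain $A\leq24Ca$. Since $A$ is arbitrary, this is a
contradiction.
\end{proof}

\end{document}
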